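\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathrm G}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\wedge}
\newcommand{\n}{\nabla}
\newcommand{\tB}{\widetilde B}
\newcommand{\HH}{\mathbb H^{3,2}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\title[ERP solutions as global attractors]{Extremally Ricci-pinched solutions as global attractors of the semi-flat G$_{\mathbf2}$-Laplacian flow}
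\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the G$_2$-Laplacian flow of semi-flat closed G$_2$-structures on flat $T^4$-bundles over compact 3-manifolds. Assuming only that the cohomology class is pulled back from the base, we show that the solution exists for all positive times and that it is exponentially asymptotic to an extremally Ricci-pinched eternal solution. No smallness or curvature assumption is needed. The proof uses a new monotone entropy, whose stationary points are extremally Ricci-pinched. We also show that every semi-flat closed G$_2$-structure on the 7-torus flows to a flat one.
\end{abstract}
\maketitle

\section{Introduction}
A $\G_2$-structure on a 7-manifold $M$ is given by a positive 3-form $\f$, which determines a Riemannian metric $g_\f$ and an orientation. When $d\f=0$, the failure of $\f$ to be parallel is measured by the 2-form $\tau=d^*\f$. Bryant \cite{Bry} proposed to deform closed $\G_2$-structures by the \emph{Laplacian flow}
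\[
\frac{\partial}{\partial t}\f(t)=\Delta_{\f(t)}\f(t)=d\tau(t).
\]
On a compact manifold the flow has a unique short-time solution \cite{BrXu}, which can be continued while its velocity is bounded \cite{LW1}.

The existing convergence theorems mostly concern torsion-free limits. They apply near a torsion-free structure \cite{LW2,LiLi}, to certain data of cohomogeneity one on the 7-torus \cite{HWY,FHY}, and to data for which the flow reduces to a complex Monge--Amp\`ere equation \cite{PiSu}. It is natural to ask what the flow does when it does not approach a torsion-free structure.

Candidates for other long-time models are the \emph{extremally Ricci-pinched} (\emph{ERP}) closed $\G_2$-structures, which realize equality in Bryant's integral inequality between the Ricci and the scalar curvature \cite{Bry}. Examples were found in \cite{Bry,Lau,KaLa,Bal}. Fino and Raffero \cite{FiRa} showed that on a compact manifold an ERP structure with $\tau\ne0$ generates the eternal solution
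\begin{equation}\label{FR}
\f+\frac{e^{\kappa t}-1}{\kappa}\,d\tau,\qquad \kappa=\frac16|\tau|^2_\f,
\end{equation}
and that no other solution becomes ERP in finite time. Characterizations of these solutions, and perturbations preserving the ERP condition, are given in \cite{Ken}. This leaves open whether ERP solutions attract other solutions as $t\to+\infty$.

In the present paper, we show that they attract every semi-flat solution in their cohomology class. A semi-flat closed $\G_2$-structure lives on a flat $T^4$-bundle over a 3-manifold $B$, and it is determined by a spacelike immersion of the universal cover of $B$ into $\R^{3,3}$ together with the volume of the fibres \cite{Bar,Don}. Our main result is Theorem \ref{Main}. It states that \emph{if $B$ is compact and $[\f]$ is pulled back from $B$, then the Laplacian flow starting from a semi-flat closed $\G_2$-structure $\f$ exists for all $t\ge0$, and it is exponentially asymptotic in $C^\infty$ to a solution of the form \eqref{FR}}. The initial datum may depend on all three variables of the base, and it may be arbitrarily far from ERP. To our knowledge, this is the first theorem giving long-time existence and convergence of the flow to a model with non-zero torsion for large inhomogeneous data on compact manifolds. We do not consider perturbations that break the semi-flat symmetry.

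The closest earlier works are those of Ball \cite{Bal}, who obtained ERP structures from maximal submanifolds of the pseudo-hyperbolic space $\HH$, and of Lambert and Lotay \cite{LaLo}, who related the semi-flat Laplacian flow to spacelike mean curvature flow. The existence of an ERP structure in the class $[\f]$ can also be deduced from \cite{Bal} and the solution of the asymptotic Plateau problem in \cite{SST}, so the new content of Theorem \ref{Main} is the behaviour of the flow. In Section \ref{SF}, we show that the flow is a spacelike mean curvature flow whose speed is the volume of the fibres, coupled to a fast diffusion equation for that volume. The speed has no a priori upper bound, and this is the main difficulty.

In Section \ref{Mon}, we prove the monotonicity of the entropy. Section \ref{LT} contains the a priori estimates. They rest on a maximum principle which mixes the slope of the immersion with the volume of the fibres, and on a two-point estimate which is insensitive to the speed. In Section \ref{As}, we prove convergence. Finally, in Section \ref{Ex} we discuss examples. In particular, \emph{every} semi-flat closed $\G_2$-structure on the compact manifold of Kath and Lauret flows to a locally homogeneous ERP solution, and every semi-flat closed $\G_2$-structure on $T^3\times T^4$ flows to a flat one.

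\section{Preliminaries}

\subsection{Closed G$_2$-structures}
A 3-form $\f$ is positive if each cotangent space has a basis, orthonormal for $g_\f$, in which
\begin{equation}\label{model}
\f=e^{123}+e^1\W(e^{45}+e^{67})+e^2\W(e^{46}-e^{57})-e^3\W(e^{47}+e^{56}).
\end{equation}
If $d\f=0$, then $d*_\f\f=\tau\W\f=-*_\f\tau$. The structure is ERP when
\begin{equation}\label{ERP}
d\tau=\tfrac16|\tau|_\f^2\,\f+\tfrac16*_\f(\tau\W\tau).
\end{equation}
We shall use that a solution of the Laplacian flow on a compact manifold is unique \cite{BrXu}, and that it extends past a finite time $T$ if $|d\tau(t)|_{\f(t)}$ is bounded on $[0,T)$ \cite[Thm.~1.6]{LW1}.

\subsection{Spacelike submanifolds of $\R^{3,3}$}
Write the points of $V=\R^{3,3}$ as $P=(y,y')\in\R^3\oplus\R^3$, and let
\[
\ip PP=|y|^2-|y'|^2,\qquad \|P\|^2=|y|^2+|y'|^2,\qquad \HH=\{\ip PP=-1\}.
\]
Let $u$ be a spacelike immersion of a 3-manifold into $V$, with induced metric $h$ and mean curvature vector $H=\Delta u$. The operators $\n$ and $\Delta$ always refer to $h$. On normal vectors we use the positive definite product $X\cdot Y=-\ip XY$, so that
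\begin{equation}\label{perp}
|X^\perp|^2=|X^\top|^2-\ip XX\qquad\text{for all }X\in V.
\end{equation}

If $h$ is complete, then the projection $y\circ u$ does not decrease lengths, so it is a covering and hence a diffeomorphism. Thus $u$ is an embedding onto the graph of a map $\psi:\R^3\to\R^3$ whose differential has singular values $\mu_i<1$. For two points $u=u(x)$ and $u'=u(x')$ of the graph, we put $q=\ip{u-u'}{u-u'}$. Jensen's inequality, applied to the length of the graph over a segment, gives
\begin{equation}\label{acausal}
q\ge\operatorname{dist}_h(x,x')^2.
\end{equation}
We measure the slope of the graph by
\[
v=\frac{dy}{dV_h}=\prod_i(1-\mu_i^2)^{-1/2},\qquad \Theta^2=|\n y|^2+|\n y'|^2=\sum_i\frac{1+\mu_i^2}{1-\mu_i^2}.
\]
Then $1\le v\le\Theta^3$ and $\Theta^2\le6v^2$. In the coordinates $y$, the eigenvalues of $(h^{ij})$ lie between $1$ and $\Theta^2$.

\subsection{Linear parabolic equations}
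Let $(a^{ij})$ be positive definite on a cylinder $Q\subset\R^3\times\R$ of radius $\rho$. If $\Psi$ is smooth and $\Psi\le0$ on the parabolic boundary of $Q$, then the Krylov--Tso maximum principle \cite{Tso} states that
\begin{equation}\label{ABP}
(\sup\Psi_+)^4\le C\rho^3\int_{\{\Psi>0\}}\frac{(\Psi_t-a^{ij}\Psi_{ij})_+^4}{\det a}\,dy\,dt,
\end{equation}
with $C$ universal. For uniformly parabolic operators we also use the Krylov--Safonov weak Harnack inequality, the interior $W^{2,p}$ estimates for continuous coefficients, and the Schauder estimates \cite[Ch.~IV, VII]{Lie}.

\section{Semi-flat closed G$_2$-structures}\label{SF}
Let $B$ be a compact connected 3-manifold without boundary, with universal cover $\tB$ and fundamental group $\Gamma$. A homomorphism $\varrho:\Gamma\to\mathrm{SL}(4,\Z)$ defines a flat torus bundle
\[
\pi:M=(\tB\times T^4)/\Gamma\longrightarrow B.
\]
\begin{definition}
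A $\G_2$-structure on $M$ is \emph{semi-flat} if its lift to $\tB\times T^4$ is invariant under the translations of $T^4$ and under $-\mathrm{id}_{T^4}$. A class in $H^3(M,\R)$ is \emph{basic} if it lies in $\pi^*H^3(B,\R)$.
\end{definition}

Let $V=\Lambda^2(\R^4)^*$ be the space of constant 2-forms on $T^4$. A semi-flat closed $\G_2$-structure has the form
\[
\f=\chi+du,\qquad \chi\in\Omega^3(B),\quad u:\tB\to V,
\]
where $du$ is $\Gamma$-equivariant. If $u$ itself is equivariant, then $[\f]=[\chi]$ is basic. Conversely, if $[\f]$ is basic, then averaging a primitive along the fibres shows that $u$ can be chosen equivariant.

The form $\f$ vanishes on the fibres, and they are orthogonal to the horizontal planes. So we can write $\f$ as in \eqref{model} with $e^1,e^2,e^3$ horizontal. Let $\varpi$ be the constant volume form of total volume one on $T^4$ which is a positive multiple of $e^{4567}$. The formula $\alpha\W\beta=2\ip\alpha\beta\varpi$ identifies $V$ with $\R^{3,3}$, and $\Gamma$ acts on $V$ by isometries. Define $s>0$ by $e^{4567}=s^{-2}\varpi$, and let $\ell=\log s$. It follows from \eqref{model} that $u$ is a spacelike immersion, that the horizontal metric is $s^2h$, and that
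\[
\chi=s^3\,dV_h,\qquad dV_\f=s\,dV_h\W\varpi,\qquad *_\f\f=s^{-2}\varpi+s*_hdu.
\]
The tangent space of $u$ consists of the self-dual 2-forms on the fibre, and the normal space of the anti-self-dual ones. This description is essentially that of \cite{Bar,Don}.

\begin{proposition}\label{torsion}
The intrinsic torsion form of $\f=\chi+du$ is
\begin{equation}\label{tau}
\tau=2*_hds+s^{-2}\big(H-du(\n\ell)\big).
\end{equation}
If $s$ and $r^2=-\ip uu>0$ are constant and $H=3u/r^2$, then $\f$ is ERP with $\kappa=3(sr)^{-2}$, and the solution \eqref{FR} is $\chi+e^{\kappa t}du$.
\end{proposition}
\begin{proof}
We have $d*_\f\f=-2\,d\ell\W e^{4567}+s^{-2}e^{123}\W(H+du(\n\ell))$. As $H$ is anti-self-dual and $du(\n\ell)$ is self-dual, applying $-*_\f$ gives \eqref{tau}. In the special case, $\tau=\kappa u$ is anti-self-dual and $|\tau|^2_\f=6\kappa$. Hence $*_\f(\tau\W\tau)=-6\kappa\chi$, and both sides of \eqref{ERP} equal $\kappa\,du$.
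\end{proof}

\begin{remark}
Conversely, every semi-flat ERP structure on $M$ with $\tau\ne0$ has basic class. Indeed, $|\tau|_\f$ is constant and $\tau^3=0$ \cite{Bry}. By \eqref{tau}, $B$ is then the disjoint union of the closed sets $\{\n\ell=0\}$ and $\{|\n\ell|=|H|\}$. The first is not empty, so $s$ is constant, and \eqref{ERP} becomes $d\tau=\kappa\,du$.
\end{remark}

\begin{proposition}
The Laplacian flow preserves the semi-flat condition, and it is given by
\begin{equation}\label{original}
\partial_tu=s^{-2}\big(H-du(\n\ell)\big),\qquad\partial_t\chi=2\Delta s\,dV_h.
\end{equation}
Pulling back by the flow of $s^{-2}\n\ell$ on $B$, and letting $L=s^2\partial_t-\Delta$, we obtain
\begin{equation}\label{system}
Lu=0,\qquad Ls=-\tfrac13|H|^2s,\qquad\partial_t\,dV_h=s^{-2}|H|^2dV_h.
\end{equation}
\end{proposition}
\begin{proof}
For each $j$, the translations of order $j$ act globally on a finite cover of $M$. By uniqueness, the flow remains invariant under them and under $-\mathrm{id}$. As these translations are dense, the flow is semi-flat. Now \eqref{original} follows from \eqref{tau}. After the change of gauge, $\partial_tu=s^{-2}H$ and $\partial_t(s^3dV_h)=3\Delta s\,dV_h$, which give \eqref{system}.
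\end{proof}

\begin{remark}
In \cite{LaLo}, the semi-flat Laplacian flow is identified with spacelike mean curvature flow by fixing $s=1$. By \eqref{system}, this condition is not preserved unless $H=0$, so we do not use the results of that paper.
\end{remark}

We can now state the main result.

\begin{theorem}\label{Main}
Let $\f$ be a semi-flat closed $\G_2$-structure on $M$ whose cohomology class is basic. Then, the Laplacian flow $\f(t)$ starting from $\f$ exists for all $t\ge0$. Moreover, there are a semi-flat ERP closed $\G_2$-structure $\f_\infty\in[\f]$ with non-zero torsion and a constant $\e>0$ with the following property. If $\f_\infty(t)$ is the eternal solution \eqref{FR} starting from $\f_\infty$, then
\[
\big|\overline\n^{\,j}\big(\f(t)-\f_\infty(t)\big)\big|\le C_j\,e^{-\e t}\qquad\text{for all }j\ge0,\ t\ge0,
\]
where the norm and the Levi-Civita connection $\overline\n$ are those of $g_{\f_\infty(t)}$.
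\end{theorem}

In particular, the curvature stays bounded, the scalar curvature converges to $-3\kappa$, and the volume grows like $e^{2\kappa t}$, where $\kappa$ is the constant of $\f_\infty$.

We collect some consequences of \eqref{system}. The quantity $\mathsf m=\int_Bs^3dV_h$ is constant, and $\max s$ is non-increasing. For a function $F$ on $V$, we have $L(F\circ u)=-\tr_hD^2F$. In particular, in the graph coordinates $y$,
\begin{equation}\label{Lgraph}
L=s^2\partial_t-h^{ij}\partial_i\partial_j .
\end{equation}
For a function $\phi$ of one variable, integration by parts gives
\begin{equation}\label{phi}
\frac d{dt}\int_B\phi(s)\,dV_h=\int_B\Big[\big(\phi-\tfrac13s\phi'\big)s^{-2}|H|^2-s^2\big(s^{-2}\phi'\big)'|\n\ell|^2\Big]dV_h.
\end{equation}
Finally, \eqref{system} is invariant under the \emph{rescaling} $(u,s)\mapsto(\lambda u,s/\lambda)$, which locally amounts to a dilation of the fibres.

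\section{A monotonicity formula}\label{Mon}
In Sections \ref{Mon}--\ref{As}, $u$ is equivariant and $(u,s)$ solves \eqref{system} on the maximal interval $[0,T)$. The letters $c,C$ denote positive constants which may depend on the solution, but not on $t$. We write $a\approx b$ if $ca\le b\le Ca$. Integrals are taken with respect to $dV_h$ unless another measure is indicated.

The function $f=-\ip uu$ descends to $B$, and it satisfies
\begin{equation}\label{f}
\n f=-2u^\top,\qquad\Delta f=2H\cdot u^\perp-6,\qquad Lf=6.
\end{equation}
At a minimum of $f$ the vector $u$ is normal, so $f\ge0$. Equality would give $u=0$ on a whole $\Gamma$-orbit. This is impossible, since $u$ is injective and $\tB\cong\R^3$ forces $\Gamma\ne1$. Hence $f>0$, and we can set
\[
r=\sqrt f,\qquad\hat u=u/r,\qquad R(t)=\min_Br,\qquad\sigma=sr,\qquad d\mu=r^{-3}dV_h .
\]
By \eqref{f}, $R$ is increasing. The quantities $\hat u$, $\sigma$ and $d\mu$ are invariant under rescaling.

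\subsection{An invariant cone}
The map $\hat u(\cdot,0)$ induces the complete metric $(h+dr^2)/r^2$, so its image $\Sigma_*\subset\HH$ is an entire spacelike graph. Let $\cN$ be the compact set of limits of $p_j/|y(p_j)|$, where $p_j$ is a divergent sequence in $\Sigma_*$. Its elements are null vectors $(\omega,\omega')$ with $|\omega|=|\omega'|=1$, and every unit vector $\omega$ occurs. Let $\cC$ be the convex cone generated by $\Sigma_*\cup\cN$. It is $\Gamma$-invariant. Fix a compact fundamental domain $\mathfrak F\subset\Sigma_*$ and a point $p_0\in\mathfrak F$.

\begin{lemma}\label{cone}
The following hold.
\begin{enumerate}[i)]
\item $-\ip pP\ge c\|P\|$ for all $p\in\mathfrak F$ and $P\in\cC$.
\item $u$ takes values in $\cC$ at all times.
\item There is $C_1$ such that, at all times, each point of $B$ has a lift with $\|\hat u\|\le C_1$.
\item $r\approx R$ and $\mu(B)\le C$.
\item For $\eta>0$, let
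\[
K_\eta=\{P\in\cC\cap\HH:\ \|P\|\le C_1,\ -\ip P{P'}\ge\eta\|P'\|\text{ for all }P'\in\cC\}.
\]
At most $C(\rho/\eta)^3$ translates $\gamma K_\eta$ meet the ball $\{\|P\|\le\rho\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{acausal}, $\ip p{p'}\le-1$ on $\Sigma_*$. Thus $\ip\cdot n\le0$ on $\Sigma_*$ for every $n\in\cN$. If $\ip pn=0$, then $n$ is orthogonal to $p$ and to $T_p\Sigma_*$, so it lies in a negative definite plane. This is impossible. The directions of $\Sigma_*\cup\cN$ form a compact set, so i) follows, and $\cC$ is closed.

Every linear function of $u$ is annihilated by $L$ and grows at most exponentially on $\tB$, while the coefficients of $L$ are $\Gamma$-invariant. The maximum principle gives ii).

Let $P\in\cC\cap\HH$, and choose a negative definite 3-plane containing $P$. As $\Sigma_*$ is a graph over the orthogonal complement, it meets this plane at a point $p$, and $-\ip pP\le1$. Moving $p$ into $\mathfrak F$ and using i), we get iii).

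For two lifts as in iii), \eqref{acausal} gives $r^2+r'^2\le-2\ip u{u'}\le Crr'$. Hence $r\approx R$. Moreover, $B$ is covered by a graph over a ball of radius $CR$, and $dV_h\le dy$. This proves iv).

Finally, let $P\in K_\eta$ and $p\in\mathfrak F$. Then
\[
\|\gamma p\|\le-C\ip p{\gamma^{-1}p_0}\le C\|\gamma^{-1}p_0\|\le-C\eta^{-1}\ip{\gamma P}{p_0}\le C\eta^{-1}\|\gamma P\|.
\]
So $\|\gamma P\|\le\rho$ implies that $\gamma\mathfrak F$ lies in the part of $\Sigma_*$ over a ball of radius $C\rho/\eta$. Comparing volumes gives v).
\end{proof}

\subsection{The entropy}
Let $\cV=\int_Bs$ be the total volume of $M$, and define
\[
\cW=\int_B\frac sf=\int_B\sigma\,d\mu,\qquad Z=H-\frac{3u^\perp}f.
\]

\begin{theorem}\label{entropy}
Along the flow,
\[
\frac{d\cW}{dt}=\cD:=\int_B\frac1{sf}\Big(\frac23|Z|^2+2|\n\log\sigma|^2\Big).
\]
Moreover, $\cW$ is bounded. If $\cD=0$, then $\f(t)$ is ERP.
\end{theorem}
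\begin{proof}
From \eqref{system} and \eqref{f}, we get
\[
\cW'=\int\frac1{sf}\Big(\frac23|H|^2-\frac{2H\cdot u^\perp}f+2|\n\ell|^2+\frac{\n\ell\cdot\n f}f\Big).
\]
Integrating $s^{-1}f^{-2}\Delta f$ by parts gives
\begin{equation}\label{zero}
0=\int\frac1{sf}\Big(\frac{6-2H\cdot u^\perp}f+\frac{\n\ell\cdot\n f}f+\frac{2|\n f|^2}{f^2}\Big).
\end{equation}
We add these two identities and use $|u^\perp|^2=f+\frac14|\n f|^2$. The sum is $\cD$. By H\"older's inequality, $\cW\le\mathsf m^{1/3}\mu(B)^{2/3}\le C$.

By \eqref{f}, $\Delta f=2Z\cdot u^\perp+6|\n r|^2$, that is,
\begin{equation}\label{div}
\operatorname{div}(r^{-3}\n f)=2r^{-3}Z\cdot u^\perp .
\end{equation}
If $\cD=0$, then $r$ and $s$ are therefore constant, and Proposition \ref{torsion} applies.
\end{proof}

Since $\cW\approx1$, we have $\cV\approx R^2$. We now show that $R$ grows at an exponential rate.

\begin{proposition}\label{growth}
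For $0\le t_0\le t<T$, the following hold.
\begin{enumerate}[i)]
\item $\cV'\ge cR^2\int_B\sigma^{-1}d\mu$, and $R(t)\ge c\,e^{c(t-t_0)}R(t_0)$.
\item If $t\le t_0+1$, then $R(t)\le CR(t_0)$. Moreover, after rescaling so that $R(t_0)=1$, at time $t$ we have
\[
\int_B\frac{|\n\ell|^2}{1+s}\le C\big(\cD+\sqrt\cD\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
If we subtract \eqref{zero} instead of adding it, we find
\[
0\le\cW'=\int\frac1{sf}\Big(\frac23|H|^2+2|\n\ell|^2-\frac6f-\frac{2|\n f|^2}{f^2}\Big).
\]
By \eqref{phi}, $\cV'=\int s^{-1}(\frac23|H|^2+2|\n\ell|^2)$, and the first inequality in i) follows. H\"older's inequality gives $\int\sigma^{-1}d\mu\ge\mu(B)^2/\cW\ge\cW^2/\mathsf m$. Hence $\cV'\ge c\cV$, which proves i).

Let $R(t_0)=1$, and consider the times at which $R\le K$. Multiply the identity $\Delta f=2Z\cdot u^\perp+6|\n r|^2$ by $\theta=(1+s)^{-1}$ and integrate. As $\n\ell=\n\log\sigma-\n r/r$ and $|u^\perp|\le r(1+|\n r|)$, we obtain
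\[
6\int\theta|\n r|^2\le2\int\theta\,r\Big(|Z|(1+|\n r|)+|\n\log\sigma||\n r|\Big).
\]
Since $\theta\le\min(1,s^{-1})$, it follows that
\[
\int\theta\big(|\n r|^2+|\n\ell|^2\big)\le C_K(\cD+\sqrt\cD),\qquad\int\theta|H|^2\le C_K(1+\cD).
\]
Let $I=\int\theta s^2$. By \eqref{phi}, $I'\le C\int\theta(|H|^2+|\n\ell|^2)\le C_K(1+\cD)$. Now $I(t_0)\le\cV(t_0)\le C$, while at the time $t_1$ when $R=K$,
\[
I(t_1)\ge\frac{\cV^2}{\int(1+s)}\ge cK .
\]
Fix $K$ so large that $I(t_1)\ge I(t_0)+1$. Then $(t_1-t_0)+\cW(t_1)-\cW(t_0)\ge c$. As $\cW$ is increasing and bounded, $R$ can be multiplied by $K$ only a bounded number of times in a unit interval. This proves ii).
\end{proof}

\begin{proposition}\label{small}
For every $\eta>0$, there is $\delta>0$ such that $\mu\{\sigma\le\delta\}\le\eta$ for all $t\in[0,T)$.
\end{proposition}
\begin{proof}
Suppose first that $T<\infty$. Then $r\approx1$, so the increasing function $\vol(B,h)$ is bounded. Choose $t_0$ after which it increases by at most $\eta$. Let $s_0=\max s(\cdot,0)$, and choose $a\in(0,1)$ so small that $\int(1-(s/s_0)^a)\le\eta$ at $t_0$. By \eqref{phi}, $\int s^a$ is non-decreasing. Thus $\int(1-(s/s_0)^a)\le2\eta$ on $[t_0,T)$, and $\vol\{s\le2^{-1/a}s_0\}\le4\eta$ there. On $[0,t_0]$, $\sigma$ has a positive minimum.

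If $T=\infty$, it is again enough to consider large times $t_0$. Rescale so that $R(t_0)=1$, and suppose that $\vol\{s\le\delta\}\ge\eta$ at $t_0$. Let $\phi$ be a decreasing function equal to $1$ on $[0,\delta]$ and to $0$ on $[2\delta,\infty)$. By \eqref{phi} and Proposition \ref{growth},
\[
\frac d{dt}\int\phi(s)\ge-C_\delta\big(\cD+\sqrt\cD\big)\qquad\text{on }[t_0,t_0+1].
\]
As $\cD$ is integrable, for $t_0$ large we get $\vol\{s\le2\delta\}\ge\eta/2$ on this whole interval. Then $\cV'\ge c\eta/\delta$ there, while $\cV\le C$. This is impossible if $\delta$ is small in terms of $\eta$.
\end{proof}

\section{Long-time existence}\label{LT}
In this section, we show that $\sigma$, $\sigma^{-1}$ and the slope of $u$ are bounded independently of time, and we deduce that $T=\infty$.

\subsection{Subsolutions}
Let $z:V\to\R^3$ be a linear map whose kernel is a null 3-plane. It restricts to an isomorphism on each spacelike 3-plane. Let $v_z>0$ be the Jacobian of $z\circ u$ with respect to $h$, and fix $k=6/5$.

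\begin{proposition}\label{sub}
The functions $w=\ell$ and $w=\log v_z-k\ell$ satisfy
\begin{equation}\label{Lw}
Lw\le C_0|\n w|^2-c_0\big(|H|^2+|\n\ell|^2\big),
\end{equation}
where $c_0$ and $C_0$ are universal positive constants.
\end{proposition}
\begin{proof}
For $w=\ell$, this follows from $L\ell=|\n\ell|^2-\frac13|H|^2$.

The function $b=\log v_z$ is the composition of the Gauss map with a function on the Grassmannian of spacelike 3-planes. Choose an orthonormal tangent frame $e_j$. Since $\ker z$ is null, there is an orthonormal normal frame $\nu_j$ with $z(\nu_j)=z(e_j)$. For a matrix $a$, the planes spanned by $e_j+\lambda\sum_la_{jl}\nu_l$ agree with a geodesic of the Grassmannian to second order in $\lambda$. Along them, $v_z$ is multiplied by $\det(I+\lambda a)\det(I-\lambda^2aa^t)^{-1/2}$. So the differential of our function is $\tr a$, and its Hessian is $\frac12\sum(a_{jl}-a_{lj})^2$.

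Write the second fundamental form as $\sum_lA_{ijl}\nu_l$. The Gauss map has tension field $\n^\perp H$ and velocity $\n^\perp(s^{-2}H)$. Therefore, identifying $\nu_j$ with $e_j$,
\[
\n_ib=\sum_jA_{ijj},\qquad Lb=-2\n\ell\cdot H-\frac12\sum_{i,j,l}(A_{ijl}-A_{ilj})^2 .
\]
For fixed $l$, the two terms $A_{jjl}-A_{jlj}$ with $j\ne l$ add up to $H_l-\n_lb$. Each of their squares occurs twice in the sum above. Hence $Lb\le-2\n\ell\cdot H-\frac12|H-\n b|^2$, and $w=b-k\ell$ satisfies
\[
Lw\le-2\n\ell\cdot H-\tfrac12|H-k\n\ell-\n w|^2+\tfrac k3|H|^2-k|\n\ell|^2 .
\]
For $\n w=0$, the right-hand side is $-\frac1{10}|H|^2-\frac45\n\ell\cdot H-\frac{48}{25}|\n\ell|^2$. This form is negative definite, as $\frac{16}{25}<\frac{96}{125}$. Young's inequality gives \eqref{Lw}.
\end{proof}

Let $\Phi=e^{mw}$ with $w$ as above. There is a universal $m_0$ such that, for all $m\ge m_0$,
\begin{equation}\label{LPhi}
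L\Phi\le-\tfrac12|\n\Phi|^2/\Phi,
\end{equation}
and, for every smooth $\zeta\ge0$ with compact support,
\begin{equation}\label{energy}
\begin{split}
\frac d{dt}\int\Phi\zeta^2\le&-\frac12\int s^{-2}\Phi\zeta^2\big(|\n\log\Phi|^2+|H|^2+|\n\ell|^2\big)\\
&+C\int s^{-2}\Phi\big(|L(\zeta^2)|+|\n\zeta|^2\big).
\end{split}
\end{equation}
Indeed, $L\Phi=\Phi(mLw-m^2|\n w|^2)$, and the left-hand side of \eqref{energy} equals
\[
\int s^{-2}\Big(\zeta^2L\Phi+\Phi L(\zeta^2)+|H|^2\Phi\zeta^2-2\n\Phi\cdot\n(\zeta^2)+2\n\ell\cdot\n(\Phi\zeta^2)\Big).
\]
For $m$ large, the cross terms are absorbed using \eqref{Lw}.

\subsection{A two-point estimate}
The last integral in \eqref{energy} involves the slope of $u$. To absorb it, we first rule out almost null chords. The idea goes back to the anti-peeling theorem of Bartnik and Simon \cite{BaSi}. Here each of the two points must be handled separately, because they move at unrelated speeds. Consider the condition
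\begin{equation}\label{I}\tag{I}
\text{there is $\eta>0$ such that $\hat u(\tB,t)\subset\Gamma K_\eta$ for all $t\in[0,T)$.}
\end{equation}
It will be established in Proposition \ref{upper}. For $P\in\cC\smallsetminus\{0\}$, let $g_P=-\ip\cdot P$.

\begin{proposition}\label{two}
There are $N,\e>0$ such that, for any two points of $\tB$ at the same time,
\[
q\ge\e\,rr'\min\big\{1,\,|g(u)/g(u')-1|^N\big\}
\]
holds with $g=f$. If \eqref{I} holds, the same is true for $g=g_P$, uniformly in $P$.
\end{proposition}
\begin{proof}
Let $n=u-u'$ and $\xi=g(u)/g(u')-1$. By symmetry, we only need to consider pairs with $\xi>0$ and $q\le rr'$. For such pairs $\xi\le C$. If $g=f$, this is Lemma \ref{cone} iv). If $g=g_P$, we may assume that $\hat u'\in K_\eta$. Then $-\ip{\hat u}{\hat u'}\le C$, so $\|\hat u\|\le C$, and $g_P(\hat u)\le C\|P\|\le Cg_P(\hat u')$.

Let $\mathfrak w=rr'\exp\big(A(f/f'+f'/f)\big)$. As $f\approx f'$, we can fix $A$ so that $\log\mathfrak w$ is uniformly convex in each of the variables $f$, $f'$, after rescaling to $R=1$. We claim that
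\[
\mathcal Z:=q-\e\,\mathfrak w\,\xi^N>0
\]
if $N>2$ is large and then $\e$ is small. By \eqref{acausal}, this holds at $t=0$. It also holds where $q=rr'$. On each compact time interval it holds near the diagonal, and the pairs with $q\le rr'$ form a compact set modulo $\Gamma$. So, if the claim fails, there is a first time at which $\mathcal Z$ has a zero minimum, at a pair with $\xi>0$ and $0<q<rr'$. We rescale so that $R=1$ at this time. There $\partial_t\mathcal Z\le0$, and $\Delta\mathcal Z\ge0$ in each variable. To reach a contradiction, it suffices to prove that $L\mathcal Z>0$ in each variable separately.

Fix one of the two variables, and let $f$ denote the value at the corresponding point. Put $\beta=\n\log(\mathfrak w\xi^N)$ and $\Xi=q(|\beta|^2+|\n f|^2)$. Below, $c$ and $C$ do not depend on $N$ or $\e$. The condition $\n\mathcal Z=0$ and \eqref{perp} give
\[
|n^\perp|\le|n^\top|=\tfrac12q|\beta|.
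\]
Moreover,
\[
\tr_hD^2\log\mathfrak w\ge c|\n f|^2-C,\qquad\tr_hD^2\xi\ge-C,\qquad|\n\log\xi|\le\frac CN\big(|\beta|+|\n f|\big).
\]
As $q=\e\mathfrak w\xi^N$, for $N$ large we obtain
\begin{equation}\label{LZ}
L\mathcal Z=-6+q\big(|\beta|^2+\tr_hD^2\log\mathfrak w+N\tr_hD^2\log\xi\big)\ge-6+c\,\Xi-C_N\e .
\end{equation}

We now bound $\Xi$ from below. The ambient gradient $X=D\log\xi$ satisfies $|\ip Xn|\ge\frac12$. If $g$ is linear, this is immediate. If $g=f$, the derivative of $f$ in the direction $n$ is $f(u)-f(u')-q$ at $u$ and $f(u)-f(u')+q$ at $u'$, and $q\le C_N\e\xi$. In both cases $\ip XX\ge-C\xi^{-2}$, so $|X^\perp|\le|\n\log\xi|+C/\xi$. Therefore
\[
\frac12\le\Big(2|\n\log\xi|+\frac C\xi\Big)|n^\top|\le\frac CN\,\Xi+C_N\sqrt{\e\,\Xi}.
\]
For $\e$ small in terms of $N$, this forces $\Xi\ge cN$. By \eqref{LZ}, $L\mathcal Z>0$ for $N$ large.
\end{proof}

The next inequality uses a subharmonic weight of small oscillation, as in Catlin's property (P) for the $\bar\partial$-Neumann problem \cite{Cat}.

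\begin{proposition}\label{Hardy}
Fix a time, and rescale so that $R=1$. For every $\eta>0$ and every smooth function $Y$ on $B$,
\begin{equation}\label{H}
\int|\n f|^2Y^2\le\eta\int\big(|\n Y|^2+|H|^2Y^2\big)+C_\eta\int Y^2 .
\end{equation}
If \eqref{I} holds, the same is true with $\Theta^2$ in place of $|\n f|^2$, for functions $Y$ on $\tB$ supported in a fixed ball $\{\|u\|\le\rho\}$.
\end{proposition}
\begin{proof}
Let $F=f$ in the first case, and $F=g_P$ for a fixed $P$ in the second. Given $d\in(0,1)$, define
\[
G(x)=\sup_{x'}\Big[\big(F(u)-F(u')\big)^2-Aq\Big].
\]
Here $x'$ ranges over $\tB$ in the first case, so that $G$ descends to $B$, and over $\{\|u'\|\le\rho\}$ in the second. By Proposition \ref{two}, we can choose $A=A(d)$ so that the bracket is negative when $|F(u)-F(u')|\ge d$. Hence $0\le G\le d^2$, and $G$ is semiconvex.

At almost every $x$, we differentiate the bracket at a maximizing $x'$. With $n=u-u'$, this gives
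\[
2A|n^\perp|\le2A|n^\top|\le|\n G|+2d|\n F|.
\]
We also have $\Delta q=6+2\ip Hn$ and, by \eqref{perp}, $|\Delta F|\le6+|H|(|\n F|+C)$. Thus, in the sense of distributions,
\begin{align*}
\Delta G&\ge2|\n F|^2-C_d-|H|\big(|\n G|+4d|\n F|+Cd\big)\\
&\ge|\n F|^2-\frac{|\n G|^2}{2d^2}-6d^2|H|^2-C_d.
\end{align*}
Multiplying by $Y^2e^{G/d^2}$ and integrating by parts, we get
\[
\int|\n F|^2Y^2\le18d^2\int\big(|\n Y|^2+|H|^2Y^2\big)+C_d\int Y^2 .
\]
This proves \eqref{H}. The span of $\cC$ contains a subspace of signature $(3,1)$, so it is non-degenerate. Hence every linear function on it is a combination of finitely many fixed $g_P$. As $u$ takes values in $\cC$, the second statement follows.
\end{proof}

\subsection{An upper bound for $\sigma$}

\begin{lemma}\label{Lm}
For every $m$, we have $\int_B\sigma^md\mu\le C_m$.
\end{lemma}
\begin{proof}
Let $m\ge m_0$. Apply \eqref{energy} on $B$ with $\Phi=s^m$ and $\zeta^2=r^{m-2}$, so that $E=\int\Phi\zeta^2=\int\sigma^mr\,d\mu$. When $R=1$, we have $|L(\zeta^2)|+|\n\zeta|^2\le C(1+|\n f|^2)$. Proposition \ref{Hardy}, with $Y=s^{-1}\Phi^{1/2}\zeta$ and $\eta$ small, absorbs the term in $|\n f|^2$ and leaves $E'\le C\int Y^2$. Undoing the rescaling,
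\[
E'\le CR\int\sigma^{m-2}d\mu\le CR^{2/m}E^{1-2/m}.
\]
By Proposition \ref{growth} i), $E(t)^{2/m}\le C+C\int_0^tR^{2/m}\le CR(t)^{2/m}$.
\end{proof}

\begin{lemma}\label{interior}
Let $\Lambda(t)=\max_{B\times[0,t]}\sigma$. If $P=\hat u(x,t)$ satisfies $\|P\|\le C_1$, then $P\in K_\eta$ with $\eta=c\Lambda(t)^{-2}$.
\end{lemma}
\begin{proof}
For $n\in\cN$, we have $g_n(u)\ge0$ by Lemma \ref{cone}. Equality cannot hold, since $n$ would then be normal. For each $n=(\omega,\omega')\in\cN$, an element $n'=(-\omega,\omega'')\in\cN$ satisfies $\ip n{n'}<0$, because $-n\notin\cC$. By compactness, $n'$ can be chosen with $-\ip n{n'}\ge c$. Let
\[
\lambda(t)=\min\Big\{\frac{g_n(u)\,g_{n'}(u)}{-\ip n{n'}}:\ x\in\tB,\ n,n'\in\cN,\ \ip n{n'}<0\Big\}.
\]
The minimum is attained by $\Gamma$-invariance. As $|n^\perp|=|n^\top|$ for null vectors,
\[
L\log(g_ng_{n'})=\frac{|n^\top|^2}{g_n^2}+\frac{|n'^\top|^2}{g_{n'}^2}\ge\frac{2|n^\top||n'^\top|}{g_ng_{n'}}\ge\frac{-\ip n{n'}}{g_ng_{n'}}.
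\]
Hence $\lambda'\ge(\max s)^{-2}\ge R^2\Lambda^{-2}$ almost everywhere. Integrating over the last unit of time, or using $\lambda\ge\lambda(0)$ if $t\le1$, Proposition \ref{growth} ii) gives $\lambda\ge cR^2\Lambda^{-2}$. It follows that $-\ip Pn\ge c\Lambda^{-2}$ for all $n\in\cN$.

Let $p=(y,y')\in\Sigma_*$, and choose $n=(\omega,\omega')\in\cN$ with $y=|y|\omega$. From $\ip pn\le0$ and $|y'|^2=1+|y|^2$, we get $\|p-|y|n\|\le1$. So $-\ip Pp\ge c\Lambda^{-2}\|p\|-C$. Moving $p$ into $\mathfrak F$, Lemma \ref{cone} i) also gives $-\ip Pp\ge c$. Together, these inequalities show that $-\ip Pp\ge c\Lambda^{-2}\|p\|$. The estimate extends to $\cC$ by convexity.
\end{proof}

By \eqref{Lgraph}, the estimate \eqref{ABP} with $a^{ij}=s^{-2}h^{ij}$ has $\det a=s^{-6}v^2$. As $v\ge1$, it implies
\begin{equation}\label{ABP2}
(\sup\Psi_+)^4\le C\rho^3\iint_{\{\Psi>0\}}s^{-2}(L\Psi)_+^4\,dV_h\,dt .
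\end{equation}
Notice that the slope does not appear here. We set $t_*=\min(1,T/2)$.

\begin{proposition}\label{upper}
We have $\sigma\le C$, and \eqref{I} holds.
\end{proposition}
\begin{proof}
Suppose that $\sigma(x_1,t_1)=\Lambda(t_1)=:\Lambda\ge1$ with $t_1\ge t_*$. Rescale so that $R(t_1)=1$, and choose the lift of $x_1$ so that $P=u(x_1,t_1)$ has $\|P/r\|\le C_1$. On $[t_1-t_*,t_1]$ we have $r\approx1$ and $s\le C\Lambda$. By Lemma \ref{interior}, $g_P(u)\ge c\Lambda^{-2}\|u\|$. Let
\[
\Psi=s-c_2\Lambda\big(1+g_P(u)\big)-C_2\Lambda(t_1-t),
\]
with $c_2$ small and $C_2$ large. Then $\Psi(x_1,t_1)\ge c\Lambda$. Moreover, $\Psi\le0$ at $t=t_1-t_*$, and $\Psi\le0$ where $\|u\|\ge C\Lambda^2$. We also have $L\Psi\le C\Lambda s^2$, and $s\ge c\Lambda$ on $\{\Psi>0\}$.

By Lemma \ref{cone} v) and Lemma \ref{interior}, the set $\{\|u\|\le C\Lambda^2\}$ covers $B$ at most $C\Lambda^{12}$ times. Now \eqref{ABP2} and Lemma \ref{Lm} give
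\[
1\le C\Lambda^6\iint_{\{\Psi>0\}}s^6\,dV_h\,dt\le C_m\Lambda^{6+12+6-m}.
\]
Taking $m=25$ bounds $\Lambda$. Condition \eqref{I} then follows from Lemma \ref{interior}.
\end{proof}

\subsection{The gradient estimate}
Let $K=K_\eta$ be as in \eqref{I}. By Lemma \ref{cone} v), a bounded subset of $V$ meets only finitely many translates of $K$. Under each of these finitely many elements of $\Gamma$, the functions $v$ and $\Theta$ change by bounded factors. So estimates on $\{\hat u\in K\}$ extend to $\{\|\hat u\|\le\rho\}$ for any fixed $\rho$.

\begin{proposition}\label{gradient}
We have $v\le C$ and $\sigma\ge c$ on $\{\hat u\in K\}$.
\end{proposition}
\begin{proof}
For $\iota\in\{\pm1\}^3$, the map $z=(y^i+\iota_iy'^i)_i$ has null kernel. Denote its Jacobian by $v_\iota$. By multilinearity of the determinant, $\sum_\iota v_\iota=8v$. Fix $m\ge m_0$, and let
\[
\Phi_\iota=(v_\iota s^{-k})^m,\qquad\tilde v=\Big(\sum_\iota v_\iota^m\Big)^{1/m},\qquad U=\sum_\iota\Phi_\iota=(\tilde vs^{-k})^m .
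\]
Then $v\le\tilde v\le8v$. Choose a cut-off function $\zeta_0\in C^\infty_c(\HH)$ equal to $1$ on $K$, and put
\[
\zeta=r^{-(km+3)/2}\zeta_0(\hat u),\qquad E=\int_{\tB}U\zeta^2=\int_{\tB}(\tilde v\sigma^{-k})^m\zeta_0^2\,d\mu .
\]
We first show that $E$ is bounded. It is invariant under rescaling, so we may assume that $R=1$ at the time considered. Let
\[
Y=s^{-1}U^{1/2}\zeta,\qquad J=\int|\n Y|^2+\big(|H|^2+|\n\log\tilde v|^2+\Theta^2\big)Y^2 .
\]
We have $|L(\zeta^2)|+|\n\zeta|^2\le C\Theta^2$. By the observation preceding the statement, the integral of $s^{-2}U\Theta^2$ over the support of $\zeta$ is at most $C\int\Theta^2Y^2$. Moreover,
\[
U|\n\log U|^2\le\sum_\iota\Phi_\iota|\n\log\Phi_\iota|^2,\qquad\n\log\tilde v=\frac1m\n\log U+k\n\ell .
\]
Summing \eqref{energy} over $\iota$ therefore gives $E'\le-cJ+C\int\Theta^2Y^2$. By Proposition \ref{Hardy},
\begin{equation}\label{EJ}
E'\le-cJ+C\int Y^2 .
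\end{equation}

We split the last integral into three parts. The set $\{\Theta\ge\Theta_0\}$ contributes at most $\Theta_0^{-2}J$. The set $\{\Theta\le\Theta_0,\ \sigma\ge\delta\}$ contributes at most a constant depending on $\Theta_0$ and $\delta$. The remaining part $\Omega$ of the support of $\zeta$ has Lebesgue measure $|\Omega|\le C\Theta_0^3\,\mu\{\sigma\le\delta\}$ in the coordinates $y$. As $h$ is bounded by the Euclidean metric, the Sobolev inequality on $\R^3$ applied to $Y\tilde v^{-1/2}$ gives
\[
\int_\Omega Y^2\le C|\Omega|^{2/3}\int\big|\n(Y\tilde v^{-1/2})\big|^2v\le C|\Omega|^{2/3}J .
\]
Choose $\Theta_0$ large, and then choose $\delta$ small using Proposition \ref{small}. Then \eqref{EJ} becomes $E'\le-cJ+C$. Since $\sigma\le C$, we have $E\le CJ$. Hence $E$ is bounded.

Thus, on each set $\{\|\hat u\|\le\rho\}$, all powers of $v\sigma^{-k}$ have bounded integrals with respect to $\mu$. As $v\ge1$ and $\sigma\le C$, the same holds for $\Theta$ and $\sigma^{-1}$.

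Now let $t_1\ge t_*$ and $\hat u(x_1,t_1)\in K$, and rescale so that $R(t_1)=1$. Let $Q$ be the cylinder of radius one around $y(x_1)$ over $[t_1-t_*,t_1]$. The graphs are 1-Lipschitz, and each contains a point of bounded norm, so $\|u\|\le C$ on $Q$. Let $\vartheta(y,t)$ be a cut-off function which vanishes on the parabolic boundary of $Q$ and equals $1$ at $(y(x_1),t_1)$. Taking $m=m_0$, \eqref{LPhi} gives $L(\vartheta^2\Phi_\iota)\le C\Theta^2\Phi_\iota$. By \eqref{ABP2} and the integral bounds, $\Phi_\iota(x_1,t_1)\le C$. So $v\le C\sigma^k$, and the statement follows from $v\ge1$ and $\sigma\le C$.
\end{proof}

\subsection{Higher derivatives}
The first step of the next proof follows Caffarelli's use of the weak Harnack inequality for elliptic systems \cite{Caf}.

\begin{proposition}\label{regularity}
Consider a solution of \eqref{system}, written as a graph $\psi$ over a cylinder in $\R^3\times\R$. If $v$, $s$ and $s^{-1}$ are bounded, then all derivatives of $D\psi$ and $s$ are bounded at a positive distance from the parabolic boundary, in terms of these bounds and that distance.
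\end{proposition}
\begin{proof}
The operator \eqref{Lgraph} is uniformly parabolic. We first find a modulus of continuity for $s$ and the tangent plane $\Pi$. Given $\e>0$, choose a finite $\e$-dense set of null 3-planes, with corresponding maps $z$. Let $\Phi_1,\dots,\Phi_l$ be the functions $s$ and $(v_zs^{-k})^{m_0}$. They are subsolutions, bounded above and below by positive constants.

Let $Q_j$ be backward parabolic cylinders with a common vertex, each $8$ times smaller than the previous one. Given $\eta>0$, there is an index $j$, bounded in terms of $\e$ and $\eta$, such that $\sup_{Q_j}\Phi_i-\sup_{Q_{j+1}}\Phi_i\le\eta$ for all $i$. Apply the weak Harnack inequality to the functions $\sup_{Q_j}\Phi_i-\Phi_i$. If $\eta$ is small, there is a point of $Q_j$ at which all of them are at most $\e$. Let $(\Pi_0,\ell_0)$ be the value of $(\Pi,\ell)$ at that point. Then, on $Q_j$ and for all $z$,
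\[
\ell-\ell_0\le C\e,\qquad\log\frac{v_z(\Pi)}{v_z(\Pi_0)}\le k(\ell-\ell_0)+C\e .
\]
In suitable frames adapted to $\Pi_0$, the plane $\Pi$ is spanned by the vectors $\cosh\lambda_i\,e_i+\sinh\lambda_i\,\nu_i$, with $\lambda_i\ge0$. If $z(\nu_i)=z(e_i)$, the logarithm above equals $\sum\lambda_i$. Hence $\sum\lambda_i+|\ell-\ell_0|\le C\e$, as required.

Now $L\psi=0$ has uniformly continuous coefficients, so $D^2\psi$ and $\partial_t\psi$ are bounded in $L^p$ for all $p$. Then $Ls=-\frac13|H|^2s$ is bounded in $L^p$, and so are $D^2s$ and $\partial_ts$. Thus $D\psi$ and $s$ are H\"older continuous. Applying the Schauder estimates alternately to $\psi$ and to $s$ completes the proof.
\end{proof}

By Propositions \ref{upper}, \ref{gradient} and \ref{regularity}, all derivatives of the rescaled solution are bounded on $\{\hat u\in K\}$, uniformly in time. By \eqref{tau}, $|d\tau(t)|_{\f(t)}$ is bounded, since rescaling does not change it. Therefore $T=\infty$.

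\section{Asymptotic behaviour}\label{As}
The function $\cD$ is integrable, and its derivative is bounded by the previous section. So $\cD\to0$. Let $\cW_\infty=\lim\cW$.

Given $t_j\to\infty$, rescale so that $R(t_j)=1$. A subsequence of the graphs converges locally smoothly to a $\Gamma$-invariant entire spacelike graph $\Sigma$, and the functions $s$ converge as well. By \eqref{I} and Lemma \ref{cone} v), $\Gamma$ acts properly and cocompactly on $\Sigma$. The action is free, since $\tB\cong\R^3$ and so $\Gamma$ is torsion-free. In the limit $\cD=0$. Hence $\sigma$ is constant and, by \eqref{div}, $\Sigma$ is a maximal submanifold of $\HH$. In particular,
\begin{equation}\label{Winf}
\cW_\infty=\mathsf m^{1/3}\mu(\Sigma/\Gamma)^{2/3}.
\end{equation}
The next lemma is an inequality of \L ojasiewicz--Simon type, in the non-degenerate case.

\begin{lemma}\label{Loj}
Let $\Sigma'$ be a $\Gamma$-invariant submanifold which is sufficiently $C^2$-close to $\Sigma$, and let $Z$ be its field $H-3u^\perp/f$. Then
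\[
|\mu(\Sigma'/\Gamma)-\mu(\Sigma/\Gamma)|\le C\int_{\Sigma'/\Gamma}|Z|^2 .
\]
If $Z=0$, then $\Sigma'$ is a rescaling of $\Sigma$.
\end{lemma}
\begin{proof}
With the metric $\ip\cdot\cdot/f$, the cone $\{f>0\}$ is the product of a timelike line, with coordinate $\log r$, and $\HH$. The functional $\mu$ is the volume in this metric, and its first variation in a normal direction $X$ is $\int Z\cdot X\,d\mu$. Write a normal field of $\Sigma$ as $X=a\,\partial_{\log r}+X'$, with $X'$ tangent to $\HH$. The second variation at $\Sigma$ is
\[
-\int\big(|\n a|^2+|\n^\perp X'|^2+3|X'|^2+|\mathrm{II}\cdot X'|^2\big),
\]
where $\mathrm{II}$ is the second fundamental form in $\HH$. It is at most $-c\|X\|^2_{H^1}$ when $\int a=0$.

After rescaling, $\Sigma'$ is the normal graph of such an $X$, with small $C^2$ norm. Let $\mu_\lambda$ be the volume of the graph of $\lambda X$. Then $\partial_\lambda\mu_\lambda=0$ at $\lambda=0$, and $-\partial_\lambda^2\mu_\lambda\approx\|X\|_{H^1}^2$ on $[0,1]$. So $|\mu_1-\mu_0|\le C\|X\|^2_{H^1}$ and
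\[
c\|X\|_{H^1}^2\le-\partial_\lambda\mu_\lambda|_{\lambda=1}\le C\|Z\|_{L^2}\|X\|_{L^2}.
\]
Both statements follow.
\end{proof}

We can now complete the proof of the main result.

\begin{proof}[Proof of Theorem \ref{Main}]
We already know that $T=\infty$. The metrics $h/r^2$ have uniformly bounded geometry and diameter, and $\sigma\approx1$. Let $\bar\sigma$ be the $\mu$-average of $\sigma$. By the Poincar\'e inequality,
\[
\mathsf m^{1/3}\mu(B)^{2/3}-\cW\le C\int(\sigma-\bar\sigma)^2d\mu\le C\cD .
\]
Together with \eqref{Winf} and Lemma \ref{Loj}, this gives $\cW_\infty-\cW\le C\cD$ along a subsequence of any sequence $t_j\to\infty$. Hence such an inequality holds for all large $t$, with a uniform constant. As $\cW'=\cD$, both $\cW_\infty-\cW$ and $\int_t^{t+1}\cD$ decay exponentially.

By interpolation with the uniform derivative bounds, the rescaled quantities $Z$ and $\n\sigma$ decay exponentially in every $C^j$ norm, at a rate independent of $j$. By \eqref{div}, so does $\n r$. Consequently
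\[
\sigma^2=\frac{\mathsf m}{\cW}+O(e^{-\e t})=\frac3\kappa+O(e^{-\e t}),\qquad\kappa:=\frac{3\cW_\infty}{\mathsf m}>0 .
\]

We return to the original gauge \eqref{original}. As $H=3u/f+Z+3\n r/r$, we obtain
\[
\partial_tu=\kappa u+r\,O(e^{-\e t}),\qquad\partial_t\chi=O(e^{-\e t}).
\]
The errors and all their derivatives are measured using $h/r^2$ and the norm $|X^\top|^2+|X^\perp|^2$ on $V$. It follows that $e^{-\kappa t}r$, $e^{-2\kappa t}h$ and the tangent planes converge, so these norms remain uniformly equivalent to the initial ones. By the usual induction on the number of derivatives \cite[\S14, \S17]{Ham}, $e^{-\kappa t}u$ and $\chi$ converge exponentially in $C^\infty$. The limits are an equivariant spacelike immersion $u_\infty$ and a volume form $\chi_\infty$ of total volume $\mathsf m$.

For $\f_\infty=\chi_\infty+du_\infty\in[\f]$, the functions $r$ and $s$ are constant, $Z=0$ and $\sigma^2=3/\kappa$. By Proposition \ref{torsion}, $\f_\infty$ is ERP and $\f_\infty(t)=\chi_\infty+e^{\kappa t}du_\infty$. On the universal cover of $M$, a dilation of the fibres takes the pair $(\f(t),\f_\infty(t))$ to $(\chi(t)+e^{-\kappa t}du(t),\f_\infty)$. The stated estimates follow.
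\end{proof}

\section{Examples}\label{Ex}
In this section, we apply Theorem \ref{Main} to two families of bundles, and we discuss the case of trivial monodromy.

\begin{example}
Let $B=T^3$, and suppose that $\varrho$ maps $\Z^3$ isomorphically onto a lattice in a conjugate $A\cong\R^3$ of the group of positive diagonal matrices in $\mathrm{SL}(4,\R)$. The group $A\ltimes\R^4$ carries Lauret's ERP structure \cite{Lau}, and the compact ERP manifold of Kath and Lauret \cite{KaLa} is of this form.

The space $V$ is a sum of non-trivial characters of $A$. So some $\gamma\in\Gamma$ has no eigenvalue $1$ on $V$ and, since $\Gamma$ is abelian, every affine action of $\Gamma$ with this linear part has a fixed point. Thus every semi-flat closed $\G_2$-structure on $M$ has basic class, and Theorem \ref{Main} applies to all of them.

The group $A$ commutes with $\Gamma$, so Lemma \ref{Loj} shows that the image of $u_\infty$ is $A$-invariant. The stabilizers in $A$ are compact, hence trivial, because the lattice $\Gamma$ acts properly. So $A$ acts simply transitively. Up to a diffeomorphism, $\f_\infty$ is therefore induced by a left-invariant ERP structure on $A\ltimes\R^4$.
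\end{example}

\begin{example}
Let $\mathcal O\cong\Z^4$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Gamma_1$ be a torsion-free subgroup of finite index in its group of norm-one units. Let $\Gamma_1$ act on $\mathcal O$ by left multiplication, and let $\Z$ act by right multiplication by the powers of a non-trivial element of $\Gamma_1$. This defines a flat torus bundle over $B=(\mathbb H^2/\Gamma_1)\times S^1$ (compare the compact example in \cite{Bal}).

For a suitable orientation of the fibres, $V=\R^{2,1}\oplus\R^{1,2}$, where $\Gamma_1$ acts on the first summand and $\Z$ acts by boosts on the second. The product of the hyperbolic plane with an invariant spacelike hyperbola is an equivariant spacelike immersion. Theorem \ref{Main} applies to every equivariant spacelike deformation of it, however large, and to every choice of the volume of the fibres.
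\end{example}

When $\varrho$ is trivial, no semi-flat closed $\G_2$-structure has basic class. In this case Proposition \ref{sub} can be used without localization.

\begin{theorem}
If $\varrho$ is trivial, then the Laplacian flow starting from any semi-flat closed $\G_2$-structure on $M=B\times T^4$ exists for all $t\ge0$ and converges smoothly to a flat $\G_2$-structure.
\end{theorem}
\begin{proof}
The group $\Gamma$ acts on the graph $u(\tB)$ by translations, which project to a fixed lattice in $\R^3$. The functions $v_\iota$ descend to $B$. By Proposition \ref{sub} and the maximum principle, $s$ and $v_\iota s^{-k}$ are bounded above. Since $1\le v=\frac18\sum v_\iota$, the functions $v$, $s$ and $s^{-1}$ are bounded. Proposition \ref{regularity} gives long-time existence with uniform bounds.

The volume $\cV$ is bounded, and $\cV'=\int s^{-1}(\frac23|H|^2+2|\n\ell|^2)$. So, in graph coordinates, the solution converges along a sequence of times to a limit with $s$ constant and $h^{ij}\psi_{ij}=0$. As $\psi$ is linear plus periodic, it is affine, and the limit is flat. By \cite{LW2}, a solution which starts sufficiently $C^\infty$-close to a torsion-free structure $\bar\f$, in the class $[\bar\f]$, converges smoothly to a structure diffeomorphic to $\bar\f$. This completes the proof.
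\end{proof}

\begin{thebibliography}{99}
\bibitem{Bal} G.~Ball, Quadratic closed G$_2$-structures, J. Lond. Math. Soc. 107 (2023); arXiv:2006.14155.
\bibitem{Bar} D.~Baraglia, Moduli of coassociative submanifolds and semi-flat G$_2$-manifolds, J. Geom. Phys. 60 (2010), 1903--1918.
\bibitem{BaSi} R.~Bartnik, L.~Simon, Spacelike hypersurfaces with prescribed boundary values and mean curvature, Comm. Math. Phys. 87 (1982), 131--152.
\bibitem{Bry} R.~L.~Bryant, Some remarks on G$_2$-structures, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.
\bibitem{BrXu} R.~L.~Bryant, F.~Xu, Laplacian flow for closed G$_2$-structures: short time behavior, arXiv:1101.2004.
\bibitem{Caf} L.~A.~Caffarelli, Regularity theorems for weak solutions of some nonlinear systems, Comm. Pure Appl. Math. 35 (1982), 833--838.
\bibitem{Cat} D.~Catlin, Global regularity of the $\bar\partial$-Neumann problem, Proc. Sympos. Pure Math. 41 (1984), 39--49.
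\bibitem{Don} S.~K.~Donaldson, Adiabatic limits of co-associative Kovalev--Lefschetz fibrations, Progr. Math. 324 (2017), 1--29.
\bibitem{FHY} J.~Fine, W.~He, C.~Yao, Convergence of the hypersymplectic flow on $T^4$ with $T^3$-symmetry, arXiv:2404.15016.
\bibitem{FiRa} A.~Fino, A.~Raffero, A class of eternal solutions to the G$_2$-Laplacian flow, J. Geom. Anal. 31 (2021), 4641--4660.
\bibitem{Ham} R.~S.~Hamilton, Three-manifolds with positive Ricci curvature, J. Differential Geom. 17 (1982), 255--306.
\bibitem{HWY} H.~Huang, Y.~Wang, C.~Yao, Cohomogeneity-one G$_2$-Laplacian flow on the 7-torus, J. Lond. Math. Soc. 98 (2018); arXiv:1709.02149.
\bibitem{KaLa} I.~Kath, J.~Lauret, A new example of a compact ERP G$_2$-structure, Bull. Lond. Math. Soc. 53 (2021).
\bibitem{Ken} A.~Kennon, Properties and perturbations of extremally Ricci-pinched G$_2$-structures, arXiv:2609.34154.
\bibitem{LaLo} B.~Lambert, J.~D.~Lotay, Spacelike mean curvature flow, J. Geom. Anal. 31 (2021); arXiv:1808.01994.
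\bibitem{Lau} J.~Lauret, Laplacian solitons: questions and homogeneous examples, Differential Geom. Appl. 54 (2017); arXiv:1703.01853.
\bibitem{LiLi} C.~Li, Y.~Li, $C^0$ stability of torsion-free G$_2$ structures along the Laplacian flow, arXiv:2611.26144.
\bibitem{Lie} G.~M.~Lieberman, Second order parabolic differential equations, World Scientific, 1996.
\bibitem{LW1} J.~D.~Lotay, Y.~Wei, Laplacian flow for closed G$_2$ structures: Shi-type estimates, uniqueness and compactness, Geom. Funct. Anal. 27 (2017), 165--233.
\bibitem{LW2} J.~D.~Lotay, Y.~Wei, Stability of torsion-free G$_2$ structures along the Laplacian flow, J. Differential Geom. 111 (2019), 495--526.
\bibitem{PiSu} S.~Picard, C.~Suan, Flows of G$_2$-structures associated to Calabi--Yau manifolds, arXiv:2209.03411.
\bibitem{SST} A.~Seppi, G.~Smith, J.~Toulisse, On complete maximal submanifolds in pseudo-hyperbolic space, arXiv:2305.15103.
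\bibitem{Tso} K.~Tso, On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic equations, Comm. Partial Differential Equations 10 (1985), 543--553.
\end{thebibliography}

\end{document}
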